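\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\ph{\varphi}
\def\ep{\varepsilon}
\def\wt{\widetilde}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\medskip}

\title{Fluctuations of a tagged particle in a hard-point gas with random masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider infinitely many point particles on the line, in thermal equilibrium, which move freely and collide elastically. Their masses are iid and bounded below, with finite mean $\bar m$ and with an infinite moment of some order less than two. We show that, for almost every choice of the masses, the diffusively rescaled path of a tagged particle converges in law in $C[0,\infty)$ to a Brownian motion. At unit density and temperature its variance parameter is $(3\bar m)^{-1/2}$, the value predicted by hydrodynamics. To prove this, we show that the equilibrium fluctuation fields of the gas obey the linearized Euler equations. The dynamics is deterministic, no parameter of the model is scaled, and no ergodic hypothesis is made.
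\end{abstract}

\section{Introduction}\label{S:intro}

Place infinitely many beads on a frictionless wire, give them thermal velocities, and paint one of them red. The red bead can never pass its neighbors, so it can travel far only if a large part of the gas travels with it. Once the initial state has been drawn, nothing random happens. Does the path of the red bead nevertheless look like a Brownian motion when it is watched for a long time?

If all the beads have the same mass, the answer has been known since the 1960s. Two such beads trade velocities when they meet. The red bead is therefore an order statistic of independent free trajectories, and its position can be found by counting how many of them have crossed a given point. If the masses differ, then every collision creates new velocities, and there are no independent trajectories to count. The gas is then expected to behave as a fluid, in which the red bead is carried back and forth by thermally excited sound waves. In this paper, we prove that this picture is correct for a class of random masses.

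Let $\{m_i\}_{i\in\ZZ}$ be iid random variables with $m_i\ge1$ and $\bar m=\EE m_0<\infty$. (Any positive lower bound can be reduced to $1$ by a change of units.) Particle $i$ has mass $m_i$, position $q_i(t)$ and right-continuous velocity $v_i(t)$. The gaps are $r_i=q_{i+1}-q_i\ge0$. Particles move with constant velocity between collisions. When particle $i$ meets particle $i+1$, it gives the latter the momentum
\begin{equation}\label{collision}
 \frac{2m_im_{i+1}}{m_i+m_{i+1}}\,(v_i(t-)-v_{i+1}(t-))>0,
\end{equation}
so that momentum and energy are both conserved.

Given the masses, let $P$ be the measure under which $q_0(0)=0$ and all the variables $r_i(0)$ and $v_i(0)$ are independent, with $r_i(0)$ exponential with mean $1$ and $v_i(0)\sim N(0,1/m_i)$. This is thermal equilibrium at unit density and temperature. We reserve $\PP$ and $\EE$ for the masses, and use $P$ and $E$ for the initial state.

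By a \emph{motion} we mean a family of trajectories obeying the above rules, such that no three particles ever meet, each particle has finitely many collisions in bounded time intervals, and $\int_0^T|v_i(t)|\,dt=o(\log|i|)$ as $|i|\to\infty$, for each $T$. The appendix contains the standard proof of the next lemma.

\begin{lemma}\label{L:dynamics}
For any sequence of masses $m_i\ge1$, $P$-almost every initial state starts a unique motion. The process $(r(t),v(t))$ is stationary. For each $T>0$, its law on $[0,T]$ is that of the right-continuous version of $(r(T-t),-v(T-t))$.
\end{lemma}

Let $X_i(t)=q_i(t)-q_i(0)$. For real $N\ge1$ and $x\in\RR$, define
\[
 F_N(x,t)=N^{-1/2}X_{\lceil Nx\rceil}(Nt).
\]
Let $c=(3/\bar m)^{1/2}$, which is the adiabatic speed of sound of the gas. Our main result is the following. Its proof is completed in Section \ref{S:barrier}.

\begin{thm}\label{T:main}
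Suppose that $\bar m<\infty$ and that $\EE m_0^p=\infty$ for some $p<2$. Let $W^+$ and $W^-$ be independent two-sided Brownian motions, and let
\begin{equation}\label{F_def}
 F(x,t)=6^{-1/2}\big(W^+(x)-W^+(x-ct)+W^-(x+ct)-W^-(x)\big).
\end{equation}
Then, for almost every sequence of masses and all $x_1,\ldots,x_d\in\RR$, the processes $(F_N(x_k,\cdot))_{k\le d}$ converge in law under $P$, in $C([0,\infty);\RR^d)$, to $(F(x_k,\cdot))_{k\le d}$.

In particular, $N^{-1/2}X_0(N\,\cdot)$ converges in law to a Brownian motion with variance parameter
\begin{equation}\label{variance}
 \lim_{t\to\infty}\frac{E|X_0(t)|^2}{t}=\frac1{\bar mc}=\frac1{\sqrt{3\bar m}}.
\end{equation}
\end{thm}

\begin{remark}\label{R:eta}
The tail of the masses enters the proof only through the number
\begin{equation}\label{eta_def}
 \eta=\inf_{M\ge2}\frac{\log M}{M\,\PP(m_0\ge M)^{1/2}},
\end{equation}
where $M$ ranges over the integers. We will prove Theorem \ref{T:main} whenever $\bar m<\infty$ and $\eta=0$. This suffices, since if $\eta>0$, then $\PP(m_0\ge M)=O(M^{-2}\log^2M)$, and all moments of order $p<2$ are finite.
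\end{remark}

\begin{remark}
The heavy particles may be arbitrarily rare. Suppose that $m_0=1$ with probability $1-\delta$, and that otherwise $m_0$ has a Pareto law of index $3/2$. As $\delta\downarrow0$, the constant \eqref{variance} tends to $3^{-1/2}\approx0.577$. At $\delta=0$, the limiting variance is $(2/\pi)^{1/2}\approx0.798$ (see \cite{Spi}). The diffusion constant is therefore discontinuous at the equal-mass gas.
\end{remark}

Theorem \ref{T:main} rests on a second result, Theorem \ref{T:Euler}. It says that when $\eta=0$, the fluctuations of volume, momentum and energy split into two sound waves of speed $c$ and a motionless heat mode. In other words, they solve the linearized Euler equations.

We do not prove these limit theorems for bounded or alternating masses, and those cases remain open. We do obtain error bounds in terms of $\eta$ for general mass laws with finite mean. For example, \eqref{variance} holds up to a small error in a mixture of two species, one of which is heavy and rare. (See Corollary \ref{C:binary}.)

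The equal-mass gas was studied by Harris \cite{Ha} and Jepsen \cite{Je}, and its invariance principle is due to Spitzer \cite{Spi}. (See also \cite{DGL}.) Changing even one mass makes the problem much harder. For a single particle of a different mass, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST86} proved diffusive upper and lower bounds. A Brownian limit was obtained in \cite{ST87} when that mass diverges at a suitable rate with the time scale.

When a positive fraction of the masses differ, the earlier work that we know of is numerical or heuristic, and it has not been unanimous. Slowly decaying velocity correlations were observed by Marro and Masoliver \cite{MM}. Simulations with alternating and with random masses in \cite{R1} suggested that $E|X_0(t)|^2$ grows like $t/\log t$. Larger simulations with alternating masses in \cite{R2} instead supported the value $1/(\bar mc)$ in \eqref{variance}, which is the prediction of fluctuating hydrodynamics \cite{vB}. To our knowledge, Theorem \ref{T:main} is the first proof of this formula, and the first central limit theorem for a tagged particle, in a hard-point gas with disordered masses.

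The problem of deriving the linearized Euler equations from Hamiltonian dynamics is described in Spohn \cite{Spo}. The difficulty is that there may be unknown conserved quantities. Olla and Xu \cite{OX} derive the equations for an anharmonic chain by adding a noise which destroys such quantities. Doyon \cite{Do} works without noise, and obtains equations on the abstract space of all conserved quantities, which is not identified. We do not identify that space either. We show only that it cannot affect the three physical fields.

Two earlier works are close to ours in their mechanism. Bernardin, Huveneers and Olla \cite{BHO} showed that Euler equations can hold without ergodicity if random masses freeze the thermal energy. Their chain is harmonic, and the freezing is due to Anderson localization. De Roeck, Huveneers and Olla \cite{DHO} bounded the energy current in a nonlinear chain by evaluating it in rare insulating regions, where it is nearly a time derivative. Their insulators are again harmonic. We also evaluate a current at rare insulators, but ours are single heavy particles, which transmit sound and block heat. That a heavy particle conducts heat poorly is familiar from the adiabatic piston problem (see \cite{CLS}). The main new ingredient here, Proposition \ref{P:barrier}, is a quantitative form of this fact which requires no mixing property of the surrounding gas.

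\section{Finite-dimensional distributions}\label{S:fdd}

We begin by fixing the masses. Say that a sequence $\gamma_i\ge0$, $i\in\ZZ$, has \emph{mean} $\bar\gamma$ if $n^{-1}\sum_{i=1}^n\gamma_i$ and $n^{-1}\sum_{i=1}^n\gamma_{-i}$ both tend to $\bar\gamma$. By a \emph{test function} we mean a bounded, piecewise continuous function with compact support. Approximation by step functions shows that, for such a sequence and any test function $\ph$,
\begin{equation}\label{Riemann}
 N^{-1}\sum_i\gamma_i\,\ph(i/N)\to\bar\gamma\int\ph(x)\,dx.
\end{equation}

Given an integer $M\ge2$, we call $b\in\ZZ$ an \emph{$M$-barrier} if
\begin{equation}\label{barrier_def}
 m_b\ge M\qquad\text{and}\qquad\sum_{0<|j-b|\le n}m_j\le4\bar mn\quad\text{for all }n\ge1.
\end{equation}
The two conditions are independent. By the maximal ergodic inequality, the second fails with probability at most $1/2$. Hence, the probability $\kappa_M$ that $0$ is an $M$-barrier satisfies
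\begin{equation}\label{kappa}
 \kappa_M\ge\tfrac12\,\PP(m_0\ge M).
\end{equation}
By the ergodic theorem, almost every sequence $\{m_i\}$ has mean $\bar m$ and is such that, for every $M$, the indicator of the $M$-barriers has mean $\kappa_M$. Except in Proposition \ref{P:infinite}, we work from now on with one such sequence, and we assume that $\eta<\infty$.

We write $\|\cdot\|_k$ for the norm in $L^k(P)$, and $\|\ph\|$ for the norm of a test function in $L^2(\RR)$. For random variables $Z=Z_N$ depending on $N$, we use the seminorm
\[
 \|Z\|_*=\limsup_{N\to\infty}\|Z_N\|_2.
\]
The letter $C$ stands for various constants which depend only on an upper bound for $\bar m$.

Let $p_i=m_iv_i$, $e_i=m_iv_i^2/2$ and $\bar r_i=r_i-1$, and define
\[
 w_i=2e_i-r_i,\qquad s_i=e_i+r_i-\tfrac32,\qquad z_i^\pm=cp_i\pm w_i.
\]
These are the linearized pressure, the heat mode, and the two sound modes. They are related by
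\begin{equation}\label{modes}
 w=2s-3\bar r,\qquad\bar r=\tfrac23s-\tfrac16(z^+-z^-).
\end{equation}
If $f$ is one of $\bar r,p,w,s,z^\pm$, then its fluctuation field is
\[
 \xi_t(f,\ph)=N^{-1/2}\sum_i\ph(i/N)f_i(Nt).
\]
We also write $\Delta_t(f,\ph)=\xi_t(f,\ph)-\xi_0(f,\ph)$.

At any fixed time, the variables $f_i$ are independent and centered, with $Ef_i^2\le6m_i$. This has two consequences that we will use often. First, by \eqref{Riemann},
\begin{equation}\label{static}
 \|\xi_t(f,\ph)\|_*\le C\|\ph\|.
\end{equation}
Second, suppose that $a_i=a_i(N)$ vanishes for $|i|>RN$, where $R$ is fixed, and that $\sup_i|a_i-\ph(i/N)|\to0$. We then say that $a$ \emph{approximates} $\ph$, and we have
\begin{equation}\label{approx}
 \sup_{t\ge0}\Big\|N^{-1/2}\sum_ia_if_i(Nt)-\xi_t(f,\ph)\Big\|_2\to0.
\end{equation}

We can now state the linearized Euler equations, in solved form. Their proof occupies Sections \ref{S:outline}--\ref{S:barrier}.

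\begin{thm}\label{T:Euler}
For all $\ph\in C_c^\infty(\RR)$ and $t\ge0$,
\begin{align}
 \|\xi_t(s,\ph)-\xi_0(s,\ph)\|_*&\le C\eta t\|\ph'\|,\label{Euler_s}\\
 \|\xi_t(z^\pm,\ph)-\xi_0(z^\pm,\ph(\cdot\pm ct))\|_*&\le C\eta t\|\ph'\|.\label{Euler_z}
\end{align}
In particular, if $\eta=0$, then these differences tend to $0$ in $L^2(P)$.
\end{thm}

In the rest of this section, we deduce from Theorem \ref{T:Euler} that the displacement of a tagged particle is approximately a sum of independent variables. We pass from the fields to the particle by means of a slowly decreasing test function, a device of Rost and Vares \cite{RV}.

Since $r_i(t)-r_i(0)=X_{i+1}(t)-X_i(t)$, any finitely supported sequence $\{a_i\}_{i\ge j}$ with $a_j=1$ satisfies
\begin{equation}\label{parts}
 X_j(t)=-\sum_{i\ge j}a_i(\bar r_i(t)-\bar r_i(0))+\int_0^t\sum_{i>j}(a_{i-1}-a_i)v_i(u)\,du.
\end{equation}
Take $a_i=(1-(i-j)/\lambda)^+$, where $\lambda>0$. The weights $a_{i-1}-a_i$ then lie in $[0,1/\lambda]$ and sum to $1$. Hence, the integrand is a centered Gaussian variable with variance at most $1/\lambda$, and
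\begin{equation}\label{ramp}
 \Big\|X_j(t)+\sum_{i\ge j}\Big(1-\frac{i-j}\lambda\Big)^+(\bar r_i(t)-\bar r_i(0))\Big\|_4\le2t\lambda^{-1/2}.
\end{equation}

\begin{thm}\label{T:rep}
Let
\[
 S_N(x,t)=\tfrac16\,\xi_0(z^+,1_{[x-ct,x)})+\tfrac16\,\xi_0(z^-,1_{[x,x+ct)}).
\]
Then $\|F_N(x,t)-S_N(x,t)\|_*\le C(\eta t)^{1/2}$ for all $x\in\RR$ and $t\ge0$.
\end{thm}

\pf Fix $R>ct$ and let $\chi(y)=(1-(y-x)/R)^+1_{\{y\ge x\}}$. Apply \eqref{ramp} at time $Nt$, with $j=\lceil Nx\rceil$ and $\lambda=RN$. By \eqref{approx}, this gives
\begin{equation}\label{rep1}
 \|F_N(x,t)+\Delta_t(\bar r,\chi)\|_*\le2tR^{-1/2}.
\end{equation}
Let $\ph$ be the convolution of $\chi$ with a smooth mollifier of width $\ep$. Since $0\le\chi\le1$ and $\chi$ has total variation $2$, we have $\|\ph-\chi\|\le C\ep^{1/2}$ and $\|\ph'\|\le C\ep^{-1/2}$. By \eqref{static}, the estimates of Theorem \ref{T:Euler} therefore hold for $\chi$, with right-hand side $C(\ep^{1/2}+\eta t\ep^{-1/2})$. The infimum of this over $\ep$ is $C(\eta t)^{1/2}$. Using \eqref{modes} and \eqref{rep1}, we obtain
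\begin{multline*}
 \big\|F_N(x,t)-\tfrac16\xi_0(z^+,\chi(\cdot+ct)-\chi)-\tfrac16\xi_0(z^-,\chi-\chi(\cdot-ct))\big\|_*\\
 \le C(\eta t)^{1/2}+2tR^{-1/2}.
\end{multline*}
The two test functions here differ from $1_{[x-ct,x)}$ and $1_{[x,x+ct)}$, respectively, by at most $ct/R$, and only on an interval of length $R+ct$. We may therefore let $R\to\infty$ and apply \eqref{static}. \qed

\begin{corollary}\label{C:fdd}
If $\eta=0$, then the finite-dimensional distributions of $F_N$ converge to those of the field $F$ in \eqref{F_def}.
\end{corollary}

\pf By Theorem \ref{T:rep}, it is enough to consider $S_N$. The vectors $(z_i^+(0),z_i^-(0))$ are independent and centered, with
\[
 E|z_i^\pm|^2=c^2m_i+3,\qquad E[z_i^+z_i^-]=c^2m_i-3,\qquad E|z_i^\pm|^4\le Cm_i^2.
\]
Since $c^2\bar m=3$, it follows from \eqref{Riemann} that the covariances of $S_N$ converge to those of $F$. Since $\{m_i\}$ has a finite mean, $\max_{|i|\le n}m_i=o(n)$, and so $\sum_{|i|\le n}m_i^2=o(n^2)$. Thus, Lyapunov's central limit theorem applies to every finite linear combination of the variables $S_N(x,t)$. \qed

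\section{Properties of the limit process and the variance}\label{S:props}

By \eqref{F_def}, each process $F(x,\cdot)$ is a Brownian motion with variance parameter $c/3=(3\bar m)^{-1/2}$, and
\[
 E[F(x,t)F(y,t)]=\tfrac13(ct-|x-y|)^+.
\]
Two distant tagged particles thus move independently until sound has had time to travel from one to the other. After that, the variance of $F(x,t)-F(y,t)$ stays fixed at $2|x-y|/3$. This is one third of what it would be if the gaps between the two particles were resampled. The remaining two thirds of the volume fluctuations belong to the heat mode, which does not move.

Theorem \ref{T:rep} also controls the variance when $\eta>0$.

\begin{corollary}\label{C:binary}
We have
\[
 \limsup_{t\to\infty}\big|t^{-1/2}\|X_0(t)\|_2-(3\bar m)^{-1/4}\big|\le C\eta^{1/2}.
\]
In particular, fix $\lambda>0$, and suppose that $m_0$ equals a large integer $M$ with probability $\lambda/M$, and equals $1$ otherwise. Then the upper and lower limits of $E|X_0(t)|^2/t$ as $t\to\infty$ are both $(3+3\lambda)^{-1/2}+O(M^{-1/4}\log^{1/2}M)$.
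\end{corollary}

\pf Apply Theorem \ref{T:rep} to $F_N(0,1)$, and use $E|S_N(0,1)|^2\to c/3$. In the special case, $\bar m=1+\lambda-\lambda/M$ and $\eta\le(\lambda M)^{-1/2}\log M$. \qed

Finally, the assumption of a finite mean is necessary for diffusive behavior.

\begin{prop}\label{P:infinite}
If $\EE m_0=\infty$, then $E|X_0(t)|^2=o(t)$ for almost every sequence of masses.
\end{prop}

\pf Let $\mu_i=m_1+\cdots+m_i$. In \eqref{parts}, take $j=0$ and $a_i=(1-\mu_i/\mu_n)^+$. The integrand is then $\mu_n^{-1}(p_1+\cdots+p_n)$, so that $\|X_0(t)\|_2\le2n^{1/2}+t\mu_n^{-1/2}$. Take $n=\lceil\ep t\rceil$. Since $\mu_n/n\to\infty$ a.s., we get $\limsup_tt^{-1/2}\|X_0(t)\|_2\le2\ep^{1/2}$, and $\ep$ is arbitrary. \qed

\section{Outline of proof of the Euler equations}\label{S:outline}

We first write down the conservation laws. For right-continuous functions $A$ and $B$ of locally bounded variation, let
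\[
 \int_0^tA\circ dB=\int_{(0,t]}\tfrac12(A(u-)+A(u))\,dB(u).
\]
With this convention, $A\circ dA=d(A^2/2)$, even when $A$ has jumps.

Let $I_i(t)$ be the total momentum that particle $i$ gives to particle $i+1$ during $(0,t]$. By \eqref{collision}, $I_i$ is nondecreasing. Define
\begin{equation}\label{YH_def}
 Y_i(t)=I_i(t)-t,\qquad H_i(t)=\int_0^tv_i\circ dY_{i-1}.
\end{equation}
The energy that particle $i$ receives from particle $i-1$ during $(0,t]$ is $\int_0^tv_i\circ dI_{i-1}=H_i(t)+X_i(t)$. Hence,
\begin{equation}\label{cons}
 \begin{split}
 r_i(t)-r_i(0)&=X_{i+1}(t)-X_i(t),\\
 p_i(t)-p_i(0)&=Y_{i-1}(t)-Y_i(t),\\
 s_i(t)-s_i(0)&=H_i(t)-H_{i+1}(t).
 \end{split}
\end{equation}
We call $H_i$ the heat passing through particle $i$. To close these equations, we will show that, inside a fluctuation field, the three currents $dX_i$, $dY_i$ and $dH_i$ may be replaced by $\bar m^{-1}p_i\,dt$, $w_i\,dt$ and $0$, respectively.

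The first two replacements are made in Section \ref{S:virial}, and need only $\bar m<\infty$. The first is a homogenization of the masses. The second would normally require ergodicity. For hard points, however, the virial theorem expresses the time average of the force in terms of energy and volume, which are themselves conserved.

The third replacement, made in Section \ref{S:barrier}, is the essential one. It is false for equal masses. Here is a heuristic explanation of why it holds for us. Suppose that particle $0$ has a large mass $M$. By \eqref{YH_def} and \eqref{cons},
\[
 H_0(t)=\frac1M\int_0^t(p_0(0)+Y_{-1}-Y_0)\circ dY_{-1}.
\]
Up to boundary terms, this is $1/M$ times the area swept out by the planar path $(Y_{-1},Y_0)$. Momentum conservation forces this path to have increments of at most diffusive size. Exponent $1/2$ is the borderline case of Young's estimate \cite{Yo} for an area, in which all dyadic scales contribute equally. We should therefore expect heat to flow at a rate of at most $M^{-1}\log M$, however the two sides may be correlated.

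By \eqref{cons}, the heat passing through a macroscopic region can be measured at any of its particles. We measure it at the $M$-barriers, of which there are about $\kappa_MN$. Averaging over them gains a factor $(\kappa_MN)^{-1/2}$. In a time of order $N$, the heat transported is then of order at most
\[
 N\cdot\frac{\log M}M\cdot(\kappa_MN)^{-1/2}=N^{1/2}\,\frac{\log M}{M\kappa_M^{1/2}},
\]
which explains \eqref{eta_def}. In the actual proof, we take the dyadic scales in space rather than in time. This reduces all but one of the terms to functions of the configuration at a single instant, whose law we know.

\section{A virial representation and estimate}\label{S:virial}

Fix an integer $\ell\ge9$. For $a\in\ZZ$, let $L_a=q_{a+\ell}-q_a$ and $\theta_{a,j}=(q_j-q_a)/L_a$. With all sums taken over $a<j<a+\ell$, define
\[
 K_a=\sum_jm_jv_j^2,\qquad U_a=\sum_j(1-\theta_{a,j})p_j,\qquad V_a=\sum_j\theta_{a,j}p_j,
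\]
and
\[
 \pi_a=\frac{K_a}{L_a}-1-\frac{v_aU_a}{L_a}-\frac{v_{a+\ell}V_a}{L_a}.
\]
We refer to the pair $(r_j,v_j)$ as \emph{site} $j$. The variable $\pi_a$ depends only on sites $a,\ldots,a+\ell$, and it is even under $v\mapsto-v$.

\begin{lemma}\label{L:virial}
Almost surely, for all $t\ge0$,
\begin{equation}\label{virial}
 Y_a(t)=U_a(t)-U_a(0)+\int_0^t\pi_a(u)\,du.
\end{equation}
Moreover, $E\pi_a=0$ and $\|\pi_a\|_8^2\le C\sum_{a<j<a+\ell}m_j$.
\end{lemma}

\pf Since no three particles meet, $L_a$ never vanishes, and each $\theta_{a,j}$ is continuous in time. Between collisions,
\[
 \dot\theta_{a,j}=L_a^{-1}\big(v_j-(1-\theta_{a,j})v_a-\theta_{a,j}v_{a+\ell}\big),
\]
so that $\dot U_a=-(\pi_a+1)$. A collision between two particles in the sum does not change $U_a$, because they have the same weight at that moment. Neither does a collision between $a+\ell-1$ and $a+\ell$, because then $\theta_{a,a+\ell-1}=1$. At a collision between $a$ and $a+1$, we have $\theta_{a,a+1}=0$, so that $U_a$ and $I_a$ have the same jump. This proves \eqref{virial}.

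The variables $K_a$ and $L_a$ are independent. The first is chi-square with $\ell-1$ degrees of freedom, and the second is gamma with shape $\ell$. Hence,
\begin{equation}\label{gamma}
 E[K_a/L_a]=1,\qquad\|K_a\|_8\le C\ell,\qquad\|1/L_a\|_8\le C/\ell.
\end{equation}
Given the gaps, $v_a$ and $U_a$ are independent centered Gaussians, with variances at most $1$ and $\sum_jm_j$, respectively. The same is true of $v_{a+\ell}$ and $V_a$. The remaining claims follow. \qed

\begin{prop}\label{P:momentum}
For all $\ph\in C_c^\infty(\RR)$ and $t\ge0$,
\[
 \Big\|\Delta_t(p,\ph)-\int_0^t\xi_u(w,\ph')\,du\Big\|_*=0.
\]
\end{prop}

\pf Let $\psi_a=N(\ph((a+1)/N)-\ph(a/N))$. By \eqref{cons} and \eqref{virial},
\begin{equation}\label{mom1}
 \Delta_t(p,\ph)=N^{-3/2}\sum_a\psi_a(U_a(Nt)-U_a(0))+\int_0^tN^{-1/2}\sum_a\psi_a\pi_a(Nu)\,du.
\end{equation}
Since $\|U_a\|_2\le\sum_{a<j<a+\ell}m_j$, the first term is $O(\ell N^{-1/2})$ in $L^2$. For the second, write
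\[
 \pi_a=\bar w_a+\rho_a-O_a-O_a',
\]
where $O_a=v_aU_a/L_a$, $O_a'=v_{a+\ell}V_a/L_a$, and
\begin{align*}
 \bar w_a&=\frac1\ell\sum_{j=a}^{a+\ell-1}w_j=\frac{K_a+m_av_a^2-L_a}\ell,\\
 \rho_a&=\frac{K_a}{L_a}-1-\bar w_a=\frac{(K_a-L_a)(\ell-L_a)}{\ell L_a}-\frac{m_av_a^2}\ell.
\end{align*}

We have $\sum_a\psi_a\bar w_a=\sum_j\bar\psi_jw_j$, where $\bar\psi_j=\ell^{-1}(\psi_{j-\ell+1}+\cdots+\psi_j)$ approximates $\ph'$. By \eqref{approx}, the contribution of $\bar w_a$ to \eqref{mom1} is $\int_0^t\xi_u(w,\ph')\,du+o(1)$ in $L^2$.

Next, $E\rho_a=0$ by \eqref{gamma}. The variables $K_a-L_a$ and $\ell-L_a$ have $L^6$ norms at most $C\ell^{1/2}$, so H\"older's inequality gives $\|\rho_a\|_2\le C/\ell$. Also, $\rho_a$ and $\rho_{a'}$ are independent when $|a-a'|\ge\ell$. Thus,
\[
 \Big\|N^{-1/2}\sum_a\psi_a\rho_a\Big\|_*^2\le C\ell^{-1}\|\ph'\|^2.
\]

Finally, if $a<a'$, then $O_a$ is odd in $v_a$, while $O_{a'}$ does not involve $v_a$. The variables $O_a$ are therefore orthogonal. Since $EO_a^2\le C\ell^{-2}\sum_{a<j<a+\ell}m_j$, it follows from \eqref{Riemann} that
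\[
 \Big\|N^{-1/2}\sum_a\psi_aO_a\Big\|_*^2\le C\ell^{-1}\|\ph'\|^2.
\]
The same bound holds for $O_a'$, which is odd in its rightmost velocity.

By stationarity and Minkowski's inequality, the seminorm in the proposition is at most $Ct\ell^{-1/2}\|\ph'\|$. It does not depend on $\ell$, so it is zero. \qed

For the other two currents, we adapt the test function to the masses. Corrections of this kind are standard for particle systems in random environments (see \cite{GJ}, for example).

\begin{lemma}\label{L:coord}
Let $\gamma_i\ge0$ have mean $1$, and let $\ph\in C_c^\infty(\RR)$. For large $N$, there are arrays $\wt\ph_i$ and $\wt\psi_i$, approximating $\ph$ and $\ph'$ respectively, such that $\wt\ph_i-\wt\ph_{i-1}=N^{-1}\gamma_i\wt\psi_i$.
\end{lemma}

\pf Define $\Gamma$ by $\Gamma(0)=0$ and $\Gamma(i)-\Gamma(i-1)=\gamma_i$, and let $\wt\ph_i=\ph(\Gamma(i)/N)$. By the mean value theorem, the identity holds with $\wt\psi_i=\ph'(y_i)$, for some $y_i\in[\Gamma(i-1)/N,\Gamma(i)/N]$. The approximation follows because $\Gamma$ is nondecreasing and $\max_{|i|\le n}|\Gamma(i)-i|=o(n)$. \qed

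\begin{prop}\label{P:volume}
For all $\ph\in C_c^\infty(\RR)$ and $t\ge0$,
\[
 \Big\|\Delta_t(\bar r,\ph)+\frac1{\bar m}\int_0^t\xi_u(p,\ph')\,du\Big\|_*=0.
\]
\end{prop}

\pf Apply Lemma \ref{L:coord} with $\gamma_i=m_i/\bar m$. By \eqref{cons},
\begin{align*}
 \sum_i\wt\ph_i(\bar r_i(Nt)-\bar r_i(0))&=-\frac1{\bar mN}\sum_i\wt\psi_im_iX_i(Nt)\\
 &=-\frac1{\bar m}\int_0^t\sum_i\wt\psi_ip_i(Nu)\,du.
\end{align*}
Multiply by $N^{-1/2}$ and use \eqref{approx}. \qed

\section{Barrier estimates and the heat mode}\label{S:barrier}

We now make the heuristic of Section \ref{S:outline} rigorous. The first step is to decompose the heat passing through a single barrier.

\begin{prop}\label{P:barrier}
Let $b$ be an $M$-barrier. Then
\begin{equation}\label{decomp}
 H_b(t)=G_b(t)-G_b(0)+\int_0^tg_b(u)\,du+Z_b(t),
\end{equation}
where the three terms have the following properties.
\begin{itemize}
\item[(i)] $G_b$ is a function of the configuration, with $\|G_b\|_2\le C$.
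\item[(ii)] $g_b$ is a function of the sites $j$ with $|j-b|\le M+9$, with $Eg_b=0$ and $\|g_b\|_2\le CM^{-1}\log M$.
\item[(iii)] $Z_b$ is an additive functional of the paths of the sites $j$ with $|j-b|\le11$. For $0\le t\le1$, we have $EZ_b(t)=0$ and $\|Z_b(t)\|_4\le CM^{-1}$.
\end{itemize}
\end{prop}

\pf We may assume $b=0$. We use the notation of Section \ref{S:virial} with $\ell=9$, and we let $n=\lfloor\log_2M\rfloor\ge1$.

Define $h_i(t)=h_i(0)+Y_i(t)$, where $h_0(0)=0$ and $h_{i-1}(0)-h_i(0)=p_i(0)$. By \eqref{cons}, we have $h_{i-1}-h_i=p_i$ at all times. By Lemma \ref{L:virial}, $h_a-U_a$ is absolutely continuous, with derivative $\pi_a$. Let $A_0=h_{-1}$ and $B_0=h_0$, and for $1\le k\le n$, let
\[
 A_k=2^{-k}\sum_{a=-2^k-9}^{-10}(h_a-U_a),\qquad B_k=2^{-k}\sum_{a=1}^{2^k}(h_a-U_a).
\]
These are the impulses on the two sides of the barrier, averaged over a distance $2^k$. Also define
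\[
 \alpha_k=A_{k-1}-A_k,\qquad\beta_k=B_{k-1}-B_k,\qquad D_k=A_k-B_k.
\]

We first estimate these quantities. For $a\ge1$,
\[
 B_0-(h_a-U_a)=p_1+\cdots+p_a+U_a,
\]
and for $a\le-10$,
\[
 A_0-(h_a-U_a)=-(p_{a+1}+\cdots+p_{-1})+U_a.
\]
Hence, $A_0-A_k$ and $B_0-B_k$ are linear combinations of the momenta $p_j$ with $0<|j|\le2^k+9$. The coefficients lie in $[-1,1]$ and depend only on the gaps in the same range. Given the gaps, these variables are centered Gaussians, and by \eqref{barrier_def} their variances are at most $C2^k$. Also, $D_k=p_0-(A_0-A_k)+(B_0-B_k)$, and $2^k\le M\le m_0$. It follows that $\alpha_k$, $\beta_k$ and $D_k$ are functions of the sites $|j|\le2^k+9$, that they are odd under $v\mapsto-v$, and that
\begin{equation}\label{bar1}
 \|\alpha_k\|_8+\|\beta_k\|_8\le C2^{k/2},\qquad\|D_k\|_8\le Cm_0^{1/2}.
\end{equation}
The last bound also holds for $D_0=p_0$.

For $k\ge1$, the derivatives $\dot A_k$ and $\dot B_k$ are averages of $2^k$ of the variables $\pi_a$. They too depend only on the sites $|j|\le2^k+9$, and they are even in $v$. Within each residue class modulo $10$, the variables $\pi_a$ are independent and centered. The Marcinkiewicz--Zygmund and Minkowski inequalities therefore give $\|\sum_a\pi_a\|_8^2\le C\sum_a\|\pi_a\|_8^2$. By Lemma \ref{L:virial} and \eqref{barrier_def}, the last sum is at most $C2^k$. Thus,
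\begin{equation}\label{bar2}
 \|\dot A_k\|_8+\|\dot B_k\|_8\le C2^{-k/2},\qquad1\le k\le n.
\end{equation}

We next derive \eqref{decomp}. By \eqref{YH_def}, we have $m_0H_0(t)=\int_0^tD_0\circ dA_0$. Fix $1\le k\le n$, and let
\[
 D'=A_k-B_{k-1}=D_{k-1}-\alpha_k=D_k-\beta_k.
\]
By the chain rule,
\begin{align*}
 D_{k-1}\circ dA_{k-1}&=D_{k-1}\circ dB_{k-1}+\tfrac12d(D_{k-1}^2),\\
 D'\circ dA_k&=D'\circ dB_{k-1}+\tfrac12d((D')^2).
\end{align*}
Subtracting the second line from the first gives
\[
 D_{k-1}\circ dA_{k-1}-D_k\circ dA_k=\alpha_k\circ dB_{k-1}-\beta_k\circ dA_k+d\big(\alpha_kD_{k-1}-\tfrac12\alpha_k^2\big).
\]
We sum this over $k$, and in the term $k=1$ we write $dB_0=dB_1+d\beta_1$. The result is \eqref{decomp}, with
\begin{align*}
 m_0G_0&=\sum_{k=1}^n\big(\alpha_kD_{k-1}-\tfrac12\alpha_k^2\big),\\
 m_0g_0&=\alpha_1\dot B_1+\sum_{k=2}^n\alpha_k\dot B_{k-1}-\sum_{k=1}^n\beta_k\dot A_k+D_n\dot A_n,\\
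 m_0Z_0(t)&=\int_0^t\alpha_1\circ d\beta_1.
\end{align*}

By \eqref{bar1}, $\|m_0G_0\|_2\le Cm_0^{1/2}\sum_{k\le n}2^{k/2}\le Cm_0$, which is (i). By \eqref{bar1} and \eqref{bar2},
\[
 \|m_0g_0\|_2\le Cn+C(m_0/M)^{1/2}.
\]
Since $m_0\ge M$, this gives $\|g_0\|_2\le CM^{-1}\log M$. Since $g_0$ is odd in $v$, it has mean zero, and (ii) is proved.

For (iii), we use the monotonicity of $I_0$. We have
\[
 \beta_1(t)-\beta_1(0)=I_0(t)-t-\int_0^t\dot B_1(u)\,du.
\]
Hence, the total variation of $\beta_1$ on $[0,1]$ is at most
\[
 I_0(1)+1+\int_0^1|\dot B_1|\,du\le|\beta_1(1)|+|\beta_1(0)|+2+2\int_0^1|\dot B_1|\,du.
\]
By \eqref{bar1}, \eqref{bar2} and stationarity, this has $L^8$ norm at most $C$. The same argument, with $I_{-1}$, bounds the total variation of $\alpha_1$, and therefore $\sup_{u\le1}|\alpha_1(u)|$. Thus, $\|m_0Z_0(t)\|_4\le C$ for $t\le1$. Finally, the time reversal of $[0,t]$ in Lemma \ref{L:dynamics} replaces $\alpha_1(u)$ and $\beta_1(u)$ by $-\alpha_1(t-u)$ and $-\beta_1(t-u)$. This changes the sign of $\int_0^t\alpha_1\circ d\beta_1$, so that $EZ_0(t)=0$. \qed

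To sum the terms $Z_b$, we need to know that distant parts of the gas are nearly independent during one unit of time. This follows from the construction of the dynamics, and is proved in the appendix.

\begin{lemma}\label{L:decouple}
Let $Z$ and $Z'$ be functionals of the paths on $[0,1]$ of the sites within distance $11$ of $b$ and of $b'$, respectively. Then
\[
 |\operatorname{Cov}(Z,Z')|\le C(1+|b-b'|)^{-2}\|Z\|_4\|Z'\|_4.
\]
\end{lemma}

\begin{corollary}\label{C:barrier}
If $\{a_b\}$ is supported on finitely many $M$-barriers, then for all $t\ge0$,
\[
 \Big\|\sum_ba_bH_b(t)\Big\|_2\le C(t+1)\frac{\log M}M\Big(\sum_ba_b^2\Big)^{1/2}+C\sum_b|a_b|.
\]
\end{corollary}

\pf We treat the three parts of \eqref{decomp} in turn. The terms $G_b$ contribute at most $C\sum_b|a_b|$.

If $b\ne b'$ are $M$-barriers, then \eqref{barrier_def} gives $M\le m_{b'}\le4\bar m|b-b'|$. The number of $M$-barriers within distance $2M+18$ of a given one is therefore at most $C$. Beyond that distance, $g_b$ and $g_{b'}$ are independent and centered. Hence,
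\[
 \Big\|\sum_ba_bg_b\Big\|_2\le C\frac{\log M}M\Big(\sum_ba_b^2\Big)^{1/2}.
\]
By stationarity, integrating over $[0,t]$ multiplies this bound by at most $t$.

For $t\le1$, Proposition \ref{P:barrier}(iii) and Lemma \ref{L:decouple} give
\[
 \Big\|\sum_ba_bZ_b(t)\Big\|_2^2\le\frac C{M^2}\sum_{b,b'}\frac{|a_ba_{b'}|}{(1+|b-b'|)^2}\le\frac C{M^2}\sum_ba_b^2.
\]
For general $t$, divide $[0,t]$ into $\lceil t\rceil$ equal intervals, and use additivity, stationarity and the triangle inequality. \qed

\noindent{\bf Proof of Theorem \ref{T:Euler}.} Fix $M\ge2$ with $\PP(m_0\ge M)>0$. Apply Lemma \ref{L:coord} with $\gamma_i=1/\kappa_M$ if $i$ is an $M$-barrier, and $\gamma_i=0$ otherwise. By \eqref{cons},
\[
 \sum_i\wt\ph_i(s_i(Nt)-s_i(0))=\sum_ba_bH_b(Nt),\qquad a_b=N^{-1}\gamma_b\wt\psi_b.
\]
By \eqref{Riemann}, $\sum_b|a_b|$ remains bounded and $N\sum_ba_b^2\to\kappa_M^{-1}\|\ph'\|^2$. Hence, \eqref{approx} and Corollary \ref{C:barrier} give
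\[
 \|\Delta_t(s,\ph)\|_*\le Ct\,\frac{\log M}{M\kappa_M^{1/2}}\,\|\ph'\|.
\]
Using \eqref{kappa} and taking the infimum over $M$ proves \eqref{Euler_s}.

By \eqref{modes}, $z^\pm=cp\pm(2s-3\bar r)$. Since $3/\bar m=c^2$ and $cw\pm c^2p=\pm cz^\pm$, Propositions \ref{P:momentum} and \ref{P:volume}, together with \eqref{Euler_s}, give
\begin{equation}\label{weak}
 \Big\|\Delta_t(z^\pm,\ph)\mp c\int_0^t\xi_u(z^\pm,\ph')\,du\Big\|_*\le C\eta t\|\ph'\|.
\end{equation}
It remains to solve this transport equation. Applying \eqref{weak} to $\ph'$ and using \eqref{static}, we find that $\|\Delta_u(z^\pm,\ph')\|_*\le C(1+\eta)u\|\ph''\|$. We substitute this back into \eqref{weak}. Fatou's lemma applies to the time integral, because $\|\Delta_u(z^\pm,\ph')\|_2$ is bounded uniformly in $u$ and $N$. Thus, for $\tau>0$,
\[
 \|\xi_\tau(z^\pm,\ph)-\xi_0(z^\pm,\ph\pm c\tau\ph')\|_*\le C\eta\tau\|\ph'\|+C(1+\eta)\tau^2\|\ph''\|.
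\]
By Taylor's theorem and \eqref{static}, the same bound holds with $\ph(\cdot\pm c\tau)$ in place of $\ph\pm c\tau\ph'$.

Now let $\tau=t/n$ and $\ph_k=\ph(\cdot\pm c(t-k\tau))$, so that $\ph_{k-1}=\ph_k(\cdot\pm c\tau)$. By stationarity, the last bound applies to each of the differences
\[
 \xi_{k\tau}(z^\pm,\ph_k)-\xi_{(k-1)\tau}(z^\pm,\ph_{k-1}),\qquad1\le k\le n.
\]
Summing over $k$ shows that the left-hand side of \eqref{Euler_z} is at most
\[
 C\eta t\|\ph'\|+C(1+\eta)t^2n^{-1}\|\ph''\|.
\]
Since $n$ is arbitrary, \eqref{Euler_z} follows. \qed

The last ingredient is tightness. It needs none of the estimates of this section, and its proof is in the appendix.

\begin{lemma}\label{L:tight}
For all $j\in\ZZ$ and $t,u\ge0$, we have $E|X_j(t)-X_j(u)|^4\le C|t-u|^2$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{T:main}.} By Remark \ref{R:eta}, we have $\eta=0$. Corollary \ref{C:fdd} then gives the convergence of the finite-dimensional distributions. We have $F_N(x,0)=0$, and Lemma \ref{L:tight} gives $E|F_N(x,t)-F_N(x,u)|^4\le C|t-u|^2$. By Kolmogorov's criterion, each family $\{F_N(x_k,\cdot)\}$ is tight in $C[0,\infty)$. Finally, \eqref{variance} follows from Corollary \ref{C:binary}. \qed

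\appendix
\section{Appendix}

Three routine lemmas remain to be proved. For the first, we use Sinai's idea \cite{Si} of cutting the gas into finite clusters at large gaps.

\medskip

\noindent{\bf Proof of Lemma \ref{L:dynamics}.} By the $n$-th \emph{ring} we mean the system of particles $|i|\le2^n$, with the given initial gaps and velocities, closed into a circle by the gap $r_{2^n}$. For each value of the total length, and after the free motion of the center of mass is removed, this system is a billiard in a simplex. Such a billiard preserves Lebesgue measure and is reversible, and almost every orbit makes finitely many reflections in bounded time intervals, all at interior points of facets. (See \cite[Chapter 6]{CFS}.) The density of the initial state of the ring is a function of the total length and total energy, which are conserved. Hence, the ring is stationary and reversible under $P$. Denote its velocities by $v_i^n$.

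Fix $T>0$. Let $\Omega_n$ be the event that
\begin{itemize}
\item[(a)] $\int_0^T|v_i^n(t)|\,dt\le n^{2/3}$ for all $|i|\le2^n$, and
\item[(b)] $r_a(0)>n/2$ and $r_{a'}(0)>n/2$ for some $a\in[-2^n,-2^{n-1})$ and some $a'\in[2^{n-1},2^n)$.
\end{itemize}
By Jensen's inequality, stationarity, and $m_i\ge1$,
\[
 E\exp\bigg(\frac1{4T^2}\Big(\int_0^T|v_i^n(t)|\,dt\Big)^2\bigg)\le E\exp(v_i(0)^2/4)\le\sqrt2.
\]
Therefore,
\begin{equation}\label{cluster}
 P(\Omega_n^c)\le2^{n+3}\exp(-n^{4/3}/(4T^2))+2\exp(-2^{n-1}e^{-n/2}).
\end{equation}
This bound is summable and does not depend on the masses.

Let $n$ be so large that $2(n+1)^{2/3}<n/2$. On $\Omega_n\cap\Omega_{n+1}$, the gaps $a$ and $a'$ provided by $\Omega_n$ stay open throughout $[0,T]$, in both the $n$-th and the $(n+1)$-st ring. The particles between them then move as an isolated system, in the same way in both rings. Thus, on $\bigcap_{k\ge n}\Omega_k$, the trajectories of the particles $|i|\le2^{n-1}$ on $[0,T]$ are the same in every ring from the $n$-th onward.

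By the Borel--Cantelli lemma, applied for each integer $T$, every trajectory is a.s.\ eventually independent of the ring. The limits form a motion, with $\int_0^T|v_i|\,dt=O(\log^{2/3}|i|)$. This motion inherits stationarity and reversibility from the rings. In any other motion, the growth condition also keeps the gaps $a$ and $a'$ open on $[0,T]$ when $n$ is large. Between them, that motion must agree with the $n$-th ring, which proves uniqueness. \qed

\noindent{\bf Proof of Lemma \ref{L:decouple}.} We may assume that $d=|b-b'|$ is large. Let $n$ be the largest integer with $2^{n+1}<d$. Carry out the above construction with $T=1$, once centered at $b$ and once centered at $b'$. By uniqueness, both give the same motion.

Let $\ep$ be the sum of the right-hand side of \eqref{cluster} over all indices $k\ge n$, and note that $\ep\le C2^{-4n}\le Cd^{-4}$. Outside an event of probability at most $\ep$, the paths of the sites near $b$ agree with those in the $n$-th ring centered at $b$. The same holds for $b'$. These two rings use disjoint sets of initial data, so they are independent. Hence,
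\[
 |P(A\cap A')-P(A)P(A')|\le4\ep
\]
for any events $A$ and $A'$ determined by the two families of paths. Davydov's inequality \cite{Da} states that such a bound implies $|\operatorname{Cov}(Z,Z')|\le C\ep^{1/2}\|Z\|_4\|Z'\|_4$. \qed

\noindent{\bf Proof of Lemma \ref{L:tight}.} By stationarity, we may take $u=0$. If $t\le1$, then $\|X_j(t)\|_4\le t\|v_j\|_4\le2t^{1/2}$. If $t>1$, apply \eqref{ramp} with $\lambda=t$. At each of the times $0$ and $t$, the sum there consists of at most $t+1$ independent centered terms with bounded fourth moments, so its $L^4$ norm is at most $Ct^{1/2}$. Hence, $\|X_j(t)\|_4\le Ct^{1/2}$. \qed

\end{document}
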